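\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sc}{\mathbb{S}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\IF}{\mathrm{IF}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}

\title{Conformal welding and Borel complexity:\\ construction and consequences}
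\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the conformal weldings form a complete analytic subset of the group of circle homeomorphisms. In particular they do not form a Borel set, which answers a question of Bishop. We first construct H\"older functions whose Schauder coefficients are switched on and off by a tree. Winding their graphs around a cylinder, we obtain circle homeomorphisms which are real-analytic outside a compact set of zero capacity, and which are weldings exactly when the tree has an infinite branch. As a further application, we show that the weldings with a unique solution form a complete coanalytic set.
\end{abstract}

\section{Introduction}\label{sec.intro}

Two discs can be glued along their boundaries by any orientation-preserving homeomorphism $h$ of the circle, and the result is a topological sphere. If this sphere can be mapped onto the Riemann sphere by a homeomorphism which is conformal on both discs, then $h$ is called a conformal welding (Definition~\ref{def.welding}). Weldings appear in Teichm\"uller theory, in the analysis of planar shapes \cite{SM}, and in the construction of random curves \cite{AJKS,She}. Characterizing them among all circle homeomorphisms is a classical problem of geometric function theory.

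The known answers are partial, and they point in different directions. Quasisymmetric maps are weldings \cite{Pfl}, and so are maps whose distortion is unbounded but suitably controlled \cite{Leh,Dav}. On the other hand, a single singular point can prevent a map from being a welding \cite{Oik,Vai}. At the opposite extreme, Bishop \cite{Bis07} proved that every log-singular map is a welding. Rodriguez has recently studied the curves which solve the problem for such maps \cite{Rod26}, and has shown that every circle homeomorphism is a composition of two weldings \cite{Rod25}.

In \cite{Bis26}, Bishop proposed to measure the difficulty of such characterization problems with descriptive set theory. He proved that the conformally removable sets do not form a Borel family, and asked whether the weldings do. Removability governs the \emph{uniqueness} of a solution to the welding problem, and there has been much progress on it; for example, Ntalampekos \cite{Nta} has just characterized it by extremal distances. These results do not decide when a solution \emph{exists}, and to our knowledge the question on weldings has remained open.

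We answer it in the negative: the set of weldings is complete analytic (Theorem~\ref{thm.main}). Therefore no Borel condition on $h$ is both necessary and sufficient, and no Borel procedure produces a solution whenever there is one (Corollary~\ref{cor.tests}). This remains true among maps which are real-analytic diffeomorphisms outside a compact set of zero logarithmic capacity, with an image of zero capacity as well. We also show that unique solvability is a complete coanalytic property (Theorem~\ref{thm.unique}).

One step of our construction resembles the method of Bayraktar, Das and Kim \cite{BDK}. They prescribe the Schauder coefficients of a path, read off its H\"older regularity from a Ciesielski-type isomorphism, and use the remaining freedom in the coefficients to build `fake' processes which pass given tests. We store a tree $T$ in the coefficients of a function $G_T$ (Theorem~\ref{thm.G}). If $T$ has no infinite branch, the graph of $G_T$ has $\sigma$-finite length and is conformally rigid. If $T$ has an infinite branch, the graph can be `opened' by a homeomorphism of bounded distortion off the graph (Section~\ref{sec.open}). We then glue two discs along a seam made of infinitely many copies of this graph. The resulting surface has two holes, which prevent a welding. In the first case the holes persist and we get a `fake' welding; in the second case they can be shrunk to points by opening all the copies (Theorem~\ref{thm.fake}).

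Several ingredients have earlier sources. Obstructing a welding by the conformal type of the glued surface goes back to Oikawa \cite{Oik}. Playing $\sigma$-finite length against non-removability in order to prove that a family is not Borel is the strategy of Bishop \cite{Bis26}. Non-removable graphs were first constructed by Kaufman \cite{Kau}, and our way of passing mass between thin rectangles with a partition of unity follows Tecu \cite{Tec} and Doherty and Miller \cite{DM}. Liu \cite{Liu} recently proved that the Brownian graph is not removable and that $2/3$ is the H\"older threshold for graphs. We claim no priority for opening a graph as such. What we need is an opening in which the masses may decay arbitrarily slowly, and we obtain it from the monotonicity of the gradient of a saddle function \cite{Roc}.

Section~\ref{sec.prelim} collects the classical results that we use. Section~\ref{sec.G} constructs the functions $G_T$, and Section~\ref{sec.open} provides the tools for opening their graphs. Section~\ref{sec.fake} builds the circle homeomorphisms and proves the main result. Section~\ref{sec.unique} treats uniqueness and removable graphs, and Section~\ref{sec.conclusion} concludes.

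\section{Schauder representation, welding and analytic sets}\label{sec.prelim}

We identify $(x,y)\in\R^2$ with $x+iy$. We write $\D$ for the unit disc, $\Sc$ for the unit circle, $\Ch$ for the Riemann sphere, and $\D^*:=\Ch\setminus\overline{\D}$. The letter $C$ denotes an absolute constant which may change from line to line.

\subsection{Schauder representation}

For $m\ge0$ and $0\le k<2^m$, the Schauder function $e_{m,k}$ is the symmetric tent of height $2^{-m/2-1}$ over $[k2^{-m},(k+1)2^{-m}]$. The coefficient $\theta_{m,k}$ of a continuous function $G$ is $2^{m/2}$ times the quantity $2G(t_2)-G(t_1)-G(t_3)$, where $t_1<t_2<t_3$ are the endpoints and the midpoint of this interval. The following result is due to Ciesielski \cite{Cie}; it is the dyadic case of \cite[Theorem~3.4]{BDK}.

\begin{proposition}[H\"older semi-norm and coefficients]\label{prop.cies}
Let $0<\alpha<1$, and suppose that $\Lambda:=\sup_{m,k}2^{m(\alpha-1/2)}|\theta_{m,k}|$ is finite. Then $\sum_{m,k}\theta_{m,k}e_{m,k}$ converges uniformly, and the $\alpha$-H\"older semi-norm of its sum is comparable to $\Lambda$, with constants depending only on $\alpha$.
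\end{proposition}

\subsection{Conformal welding}

Let $\cH$ be the group of orientation-preserving homeomorphisms of $\Sc$. With the topology of uniform convergence, it is a Polish group.

\begin{definition}[Conformal welding]\label{def.welding}
A \emph{solution} for $h\in\cH$ is a pair of continuous injective maps $f:\overline{\D}\to\Ch$ and $f^*:\overline{\D^*}\to\Ch$, holomorphic in the interior, such that
\[
f(\D)\cap f^*(\D^*)=\emptyset \qquad\text{and}\qquad f=f^*\circ h \ \text{ on }\Sc .
\]
We call $h$ a \emph{welding} if it has a solution, and denote the set of weldings by $\cW$. We denote by $\cU$ the set of weldings whose solution is unique up to composing both maps with one M\"obius transformation.
\end{definition}

The sets $f(\D)$ and $f^*(\D^*)$ are then the two sides of the Jordan curve $\Gamma=f(\Sc)$. A compact set is \emph{removable} if every homeomorphism of $\Ch$ which is conformal off the set is a M\"obius transformation. Two solutions for the same $h$ differ by a homeomorphism which is conformal off $\Gamma$, and composing a solution with such a homeomorphism gives a solution. Hence $h\in\cU$ if and only if $\Gamma$ is removable.

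\begin{definition}[Almost analytic homeomorphism]
We call $h\in\cH$ \emph{almost analytic} if there is a compact set $Z\subset\Sc$ such that $Z$ and $h(Z)$ have zero logarithmic capacity, and $h$ is real-analytic with non-vanishing derivative on $\Sc\setminus Z$.
\end{definition}

Such a map and its inverse send null sets to null sets, so both are absolutely continuous. We shall use three classical theorems.

\begin{proposition}\label{prop.classical}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item (Besicovitch \cite{Bes}.) A continuous function on a planar domain which is holomorphic outside a relatively closed set of $\sigma$-finite length is holomorphic.
\item (Rad\'o; \cite[Theorem~2.11]{Pom}.) Let $\gamma_n,\gamma:\Sc\to\C$ be positively oriented Jordan curves with $\gamma_n\to\gamma$ uniformly. Let $f_n,f$ be the conformal maps of $\D$ onto their inner domains whose continuous extensions agree with $\gamma_n,\gamma$, respectively, at $-1,-i,1$. Then $f_n^{-1}\circ\gamma_n\to f^{-1}\circ\gamma$ uniformly.
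\item (Pfluger; \cite[Theorem~9.17]{Pom}.) If $Z\subset\Sc$ is compact and the family of curves in $\D$ joining $\{|z|=1/3\}$ to $Z$ has modulus zero, then $Z$ has zero capacity.
\end{enumerate}
\end{proposition}

Statement (ii) is usually given as the uniform convergence on $\overline\D$ of the maps normalized at an interior point. For those maps, the convergence of $f_n^{-1}\circ\gamma_n$ follows from the uniform continuity of $f^{-1}$. The M\"obius transformations which change the normalization then converge as well, and this gives (ii).

\begin{lemma}[Straightening]\label{lem.straight}
Let $F$ be a homeomorphism of a Riemann surface $X$ onto an open subset of $\Ch$. Suppose that, outside a closed set $Z\subset X$, it is a $C^1$ diffeomorphism with $|F_{\bar z}|\le\frac12|F_z|$. Then there is a quasiconformal map $Q$ of $\Ch$, fixing $0$ and $\infty$, such that $Q\circ F$ is conformal on $X\setminus Z$.
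\end{lemma}

\begin{proof}
Let $\nu$ be the Beltrami coefficient of $F^{-1}$ on $F(X\setminus Z)$, and zero elsewhere. Since $|\nu|\le1/2$, the measurable Riemann mapping theorem \cite{AB} gives a normalized $Q$ with coefficient $\nu$. On $F(X\setminus Z)$ the maps $Q$ and $F^{-1}$ have the same coefficient, so $Q\circ F$ is conformal on $X\setminus Z$.
\end{proof}

\subsection{Analytic sets and trees}

A subset of a Polish space is \emph{analytic} if it is the projection of a Borel set, and \emph{coanalytic} if its complement is analytic. An analytic set is \emph{complete} if every analytic subset of the Baire space is a continuous preimage of it; complete coanalytic sets are defined likewise. A complete analytic set is not coanalytic, and hence not Borel.

A \emph{tree} is a non-empty set of finite sequences of non-negative integers which is closed under taking initial segments. Identifying trees with their indicator functions, we get a compact metrizable space $\Tr$. A tree is \emph{ill-founded} if it contains all initial segments of some infinite sequence, and \emph{well-founded} otherwise. The set $\IF\subset\Tr$ of ill-founded trees is complete analytic \cite[Theorem~27.1]{Kec}.

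\begin{lemma}[Upper bounds]\label{lem.upper}
The set $\cW$ is analytic and the set $\cU$ is coanalytic.
\end{lemma}

\begin{proof}
Consider the triples $(h,f,f^*)$ in the Polish space $\cH\times C(\overline\D,\Ch)\times C(\overline{\D^*},\Ch)$ such that $(f,f^*)$ is a solution for $h$ and $f$ maps $-1,-i,1$ to $0,1,\infty$. Injectivity and disjointness of the images are $G_\delta$ conditions, and the other conditions are closed. So these triples form a Borel set, whose projection is $\cW$. The set $\cU$ consists of those $h$ whose section is a single point, and it is coanalytic by Lusin's theorem \cite[Theorem~18.11]{Kec}.
\end{proof}

\section{Schauder coefficients indexed by a tree}\label{sec.G}

\subsection{Nodes and their rectangles}

For $n\ge0$ we fix heights $\eta_n$, ratios $M_n$, levels $L_n$ and widths $w_n$ by
\[
\eta_n:=2^{-n^2},\qquad M_n:=\frac{\eta_n}{\eta_{n+1}}=2^{2n+1},\qquad L_n:=2n^2+10n,\qquad w_n:=2^{-L_n}.
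\]
Since $\sum_j1/M_j=2/3<\log2$, we have
\begin{equation}\label{eq.scales}
\prod_{j<n}(M_j+1)\le\frac2{\eta_n},\qquad \frac{w_n}{\eta_n^2}=2^{-10n},\qquad \frac{w_n}{\eta_{n+2}^2}=2^{8-2n}.
\end{equation}

\begin{definition}[Nodes]
A node $v$ of generation $n$ carries a closed dyadic interval $I_v$ of length $w_n$, a height $y_v\in\eta_n\Z$, and a binary word $s(v)$ of length $n$. We divide $I_v$ into eight equal parts by points $t^v_0<\dots<t^v_8$, and set
\[
P_v:=[t^v_3,t^v_5],\qquad x_v:=t^v_4,\qquad R_v:=I_v\times[y_v-\eta_n,\,y_v+2\eta_n].
\]
Generation $0$ consists of the root $o$, with $I_o=[0,1]$, $y_o=0$ and the empty word. For each $k=0,\dots,M_n$, a node $v$ of generation $n$ has three children of height $y_v+k\eta_{n+1}$: \emph{one} with the word $s(v)0$, and \emph{two} with the word $s(v)1$. The intervals of these $3(M_n+1)$ children are chosen pairwise disjoint inside $P_v$, once and for all.
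\end{definition}

There is room for this choice, since $P_v$ contains $2^{4n+10}$ dyadic intervals of length $w_{n+1}$. The intervals of each generation are pairwise disjoint, and $R_u\subset R_v$ when $u$ is a child of $v$. By \eqref{eq.scales}, generation $n$ has at most $2\cdot3^n/\eta_n$ nodes.

For an infinite binary sequence $\beta=(\beta_1,\beta_2,\dots)$, let $\cN_n(\beta)$ be the set of nodes with the word $\beta_1\cdots\beta_n$, and define the compact set
\[
E_\beta:=\bigcap_{n\ge1}\ \bigcup_{v\in\cN_n(\beta)}R_v .
\]

\begin{definition}[Active nodes]
Every binary word can be written uniquely as $0^{n_1}1\,0^{n_2}1\cdots0^{n_k}1\,0^{l}$ with $k,l,n_1,\dots,n_k\ge0$. It is \emph{admissible} for a tree $T$ if $(n_1,\dots,n_k)\in T$. A node is \emph{active} if its word is admissible, and an infinite binary sequence is admissible if all its initial words are.
\end{definition}

Ancestors of active nodes are active. Moreover, $T$ is ill-founded if and only if some admissible sequence contains infinitely many ones.

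\subsection{Construction of the functions}

Let $v$ be a node of generation $n\ge1$ with parent $v'$, and put $d:=y_v-y_{v'}\in[0,\eta_{n-1}]$. Let $\psi_v$ be the function which vanishes outside $I_v$, is affine between consecutive points $t^v_j$, and takes at $t^v_0,\dots,t^v_8$ the values
\[
0,\quad d+4\eta_n,\quad d-4\eta_n,\quad d,\quad d,\quad d,\quad d-4\eta_n,\quad d+4\eta_n,\quad 0 .
\]
Thus $\psi_v$ lifts the plateau $P_v$ to the height of $v$, and places an upward and a downward spike on each side of it. It is a combination of the seven Schauder functions of levels $L_n$, $L_n+1$ and $L_n+2$ which are supported in $I_v$. Different nodes use different Schauder functions.

\begin{theorem}[Construction of $G_T$]\label{thm.G}
For $T\in\Tr$, consider the Schauder series
\[
G_T(x):=(8x-7)_++\sum_{v\ne o,\ v\text{ active}}\psi_v(x),\qquad x\in[0,1],
\]
and let $K_T$ be the set of points which lie in the interval of an active node in every generation. Then the following properties hold.
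\begin{enumerate}[label=(G \roman*),leftmargin=4em]
\item For every $\alpha<1/2$, the map $T\mapsto G_T$ is continuous from $\Tr$ to $C^\alpha([0,1])$. We have $G_T(0)=0$ and $G_T(1)=1$.
\item If $v$ is active and of generation $n\ge1$, then $y_v-\eta_n<G_T<y_v+2\eta_n$ on $P_v$. Moreover, $G_T=y_v+4\eta_n$ at $t^v_1,t^v_7$ and $G_T=y_v-4\eta_n$ at $t^v_2,t^v_6$, and $|G_T-y_v|\le4\eta_n$ on $[t^v_1,t^v_7]$. In particular, $|G_T|\le3$.
\item The set $K_T$ is compact and null, and $G_T$ is piecewise affine near every point outside $K_T$. The graph of $G_T$ over $K_T$ is the union of the sets $E_\beta$ over all admissible $\beta$.
\item If $T$ is well-founded, then the graph of $G_T$ has $\sigma$-finite length.
\end{enumerate}
\end{theorem}

\begin{proof}
We take the properties in order.

\textbf{(G i)} For a node of generation $n$ we have $|\psi_v|\le3\eta_{n-1}$. Its Schauder coefficients therefore satisfy
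\[
2^{m(\alpha-\frac12)}|\theta_{m,k}|\le12\,\eta_{n-1}2^{\alpha m}\le24\cdot2^{-(n-1)^2+\alpha(2n^2+10n)},
\]
and the right-hand side tends to zero as $n\to\infty$. The coefficients belonging to the first $n$ generations depend on finitely many coordinates of $T$. Proposition~\ref{prop.cies} now gives both the regularity and the continuity in $T$. All $\psi_v$ vanish at $0$ and $1$.

\textbf{(G ii)} By induction, the sum of the series up to generation $n$ equals $y_v$ on $P_v$. Later terms change it within $I_v$ only on $P_v$, which gives the values at the spikes. On $P_v$, each later partial sum is piecewise affine, and its values at the vertices are $y_v$, $y_u$ or $y_u\pm4\eta_m$, where $u$ is a descendant of $v$ of generation $m>n$. Since $\eta_{j+1}\le\eta_j/8$ for $j\ge1$, we have
\[
y_v\le y_u\le y_v+\eta_n+\eta_{n+1}+\dots\le y_v+\tfrac87\eta_n,\qquad 4\eta_m\le\tfrac12\eta_n .
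\]
This proves the bounds on $P_v$, and hence on $[t^v_1,t^v_7]$. The bound $|G_T|\le3$ follows from the case $n=1$.

\textbf{(G iii)} The measure of $K_T$ is at most $2\cdot3^nw_n/\eta_n\to0$. Near a point outside $K_T$ the series is a finite sum. A point $x\in K_T$ lies in the plateaus of a chain of active nodes, whose words define an admissible $\beta$, and $(x,G_T(x))\in E_\beta$ by (G ii). Conversely, if $\beta$ is admissible and $(x,y)\in E_\beta$, then $x\in K_T$ and $|y-G_T(x)|\le3\eta_n$ for all $n$.

\textbf{(G iv)} If $T$ is well-founded, each admissible $\beta$ has finitely many ones, so there are countably many such $\beta$. If $\beta$ has $k$ ones, then $\cN_n(\beta)$ has at most $2^{k+1}/\eta_n$ elements by \eqref{eq.scales}. The corresponding rectangles have diameter at most $4\eta_n$, so $E_\beta$ has finite length. By (G iii), the rest of the graph is covered by countably many segments.
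\end{proof}

\section{Opening a graph}\label{sec.open}

This section treats the ill-founded case. We first explain how a potential with a large mixed derivative can still produce a homeomorphism of bounded distortion.

\begin{lemma}[Saddle maps]\label{lem.saddle}
Let $W\subset\R^2$ be a product of two open intervals, let $Z\subset W$ be relatively closed, and let $U\in C^1(W)\cap C^2(W\setminus Z)$. Suppose that $\Theta:=U+x^2/4-y^2/4$ is convex in $x$ and concave in $y$, and that $|U_{xx}|,|U_{yy}|\le1/2$ on $W\setminus Z$. Then
\begin{equation}\label{eq.F}
F:=(x+U_x)+i\,(y-U_y)
\end{equation}
is continuous and injective on $W$. On $W\setminus Z$ it is a $C^1$ diffeomorphism with $|F_{\bar z}|\le\frac12|F_z|$.
\end{lemma}

\begin{proof}
For $z=(x,y)$ and $z'=(x',y')$, convexity and concavity give
\begin{align*}
\Theta(x',y)-\Theta(x,y)&\ge\Theta_x(z)(x'-x), & \Theta(x,y')-\Theta(x',y')&\ge\Theta_x(z')(x-x'),\\
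\Theta(x,y)-\Theta(x,y')&\ge\Theta_y(z)(y-y'), & \Theta(x',y')-\Theta(x',y)&\ge\Theta_y(z')(y'-y).
\end{align*}
The left-hand sides add up to zero, so
\[
\big(\Theta_x(z)-\Theta_x(z')\big)(x-x')-\big(\Theta_y(z)-\Theta_y(z')\big)(y-y')\ge0 .
\]
Since $F=z/2+(\Theta_x,-\Theta_y)$, we obtain $\langle F(z)-F(z'),z-z'\rangle\ge|z-z'|^2/2$, and $F$ is injective.

On $W\setminus Z$, the numbers $A:=1+U_{xx}$ and $B:=1-U_{yy}$ lie in $[1/2,3/2]$, and
\[
F_{\bar z}=\frac{A-B}2,\qquad F_z=\frac{A+B}2-iU_{xy}.
\]
As $|A-B|\le(A+B)/2$, we have $F_z\neq0$ and $|F_{\bar z}|\le\frac12|F_z|$, whatever the size of $U_{xy}$.
\end{proof}

We next construct a potential whose second derivative in $x$ is a measure carried by $E_\beta$. Each digit $1$ of $\beta$ halves the bound on the atoms of the approximating measures, so infinitely many ones make the potential continuously differentiable.

\begin{proposition}[Potential along a branch]\label{prop.V}
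Suppose that $\beta$ contains infinitely many ones. Then there are a smooth function $\varphi\ge0$, supported in $[0,2]$ and satisfying $\sum_{k\in\Z}\varphi(y-k)=1$, and a function $V\in C^1(\R^2)$ with the following properties.
\begin{enumerate}[label=(V \roman*),leftmargin=4em]
\item $V$ is convex in $x$, and $V_{yy}$ exists and is continuous on $\R^2$.
\item $V=0$ if $x\le0$ or $y\notin[0,2]$, and $V_x(x,y)=\varphi(y)$ if $x\ge1$.
\item On $\R^2\setminus E_\beta$, the function $V$ is of class $C^2$ and $V_{xx}=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\cN_n:=\cN_n(\beta)$ and $k_n:=\beta_1+\dots+\beta_n$, so that $k_n\to\infty$. Fix a smooth non-decreasing function $\chi$ which equals $0$ on $(-\infty,1/2]$ and $1$ on $[1,\infty)$. For a node $v$ of generation $n$, put
\[
\varphi_v(y):=\chi\Big(\frac{y-y_v}{\eta_{n+1}}\Big)-\chi\Big(\frac{y-y_v-\eta_n}{\eta_{n+1}}\Big).
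\]
Then $0\le\varphi_v\le1$, and the support of $\varphi_v$ lies in $[y_v+\eta_{n+1}/2,\ y_v+\eta_n+\eta_{n+1}]$. We set $\varphi:=\varphi_o$; its integer translates add up to $1$ by telescoping.

Take one child $u$ of $v$ at each of the $M_n+1$ heights. The sum of the functions $\varphi_u$ telescopes to
\[
\chi\Big(\frac{y-y_v}{\eta_{n+2}}\Big)-\chi\Big(\frac{y-y_v-\eta_n-\eta_{n+1}}{\eta_{n+2}}\Big),
\]
which equals $1$ on the support of $\varphi_v$, because $\eta_{n+2}\le\eta_{n+1}/2$. For $v\in\cN_n$ with ancestors $o=v_0,v_1,\dots,v_n=v$, define the mass
\[
\mu_v(y):=2^{-k_n}\prod_{j=0}^n\varphi_{v_j}(y).
\]
At each height, $v$ has $2^{\beta_{n+1}}$ children in $\cN_{n+1}$. Hence mass is conserved:
\begin{equation}\label{eq.mass}
\mu_v=\sum_{u\in\cN_{n+1},\ u\text{ child of }v}\mu_u,\qquad\text{and}\qquad 0\le\mu_v\le2^{-k_n}.
\end{equation}

Since $\sum_{j\le n}\eta_{j+1}^{-1}\le2\eta_{n+1}^{-1}$, the product rule gives $|\mu_v^{(r)}|\le C2^{-k_n}\eta_{n+1}^{-r}$ for $r=0,1,2$. In each generation, a given $y$ lies in the support of $\varphi_u$ for at most two heights $y_u$. So $y$ lies in the support of $\mu_v$ for at most $2^{n+k_n}$ nodes $v\in\cN_n$, and
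\begin{equation}\label{eq.massder}
\sum_{v\in\cN_n}|\mu_v^{(r)}(y)|\le C\,2^n\eta_{n+1}^{-r},\qquad r=0,1,2 .
\end{equation}
We now define
\[
D_n(x,y):=\sum_{v\in\cN_n}\mu_v(y)\mathbf 1_{\{x>x_v\}},\qquad
V_n(x,y):=\int_{-\infty}^xD_n(t,y)\,dt=\sum_{v\in\cN_n}\mu_v(y)(x-x_v)_+ .
\]

\textbf{(V i)} Denoting the parent of $u$ by $u'$, we have by \eqref{eq.mass}
\[
V_{n+1}-V_n=\sum_{u\in\cN_{n+1}}\mu_u(y)\big[(x-x_u)_+-(x-x_{u'})_+\big].
\]
Each bracket is at most $w_n$ in absolute value. From \eqref{eq.massder} and \eqref{eq.scales},
\[
\big|\partial_y^r(V_{n+1}-V_n)\big|\le C\,2^nw_n\eta_{n+2}^{-2}\le C\,2^{-n},\qquad r=0,1,2 .
\]
Thus $V_n$ converges uniformly to a function $V$ which is convex in $x$, and $V$, $V_y$, $V_{yy}$ are continuous.

It remains to show that $V_x$ is continuous. Let $m\ge n$ and $v\in\cN_n$. By \eqref{eq.mass}, the descendants of $v$ contribute to $D_m(x,y)$ the amount
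\begin{equation}\label{eq.contrib}
0\ \text{ to the left of }I_v,\qquad \mu_v(y)\ \text{ to the right of }I_v,\qquad\text{a number in }[0,\mu_v(y)]\ \text{ on }I_v .
\end{equation}
Let $\widetilde D_n$ be the continuous function obtained from $D_n$ by replacing each indicator with an affine ramp across $I_v$. The intervals $I_v$ are disjoint, so $|D_m-\widetilde D_n|\le2^{-k_n}$ for all $m\ge n$. As $k_n\to\infty$, the functions $D_m$ converge uniformly to a continuous function $D$. Therefore $V_x=D$ and $V\in C^1(\R^2)$.

\textbf{(V ii)} All masses vanish outside $[0,2]$, and $\sum_{v\in\cN_n}\mu_v=\varphi$ by \eqref{eq.mass}. The claims thus hold for each $V_n$, and pass to the limit.

\textbf{(V iii)} Let $(x_0,y_0)\notin E_\beta$, and choose $n$ such that this point lies in no $R_v$ with $v\in\cN_n$. For each such $v$, either $x_0\notin I_v$ or $\mu_v$ vanishes near $y_0$. By \eqref{eq.contrib}, near $(x_0,y_0)$ the function $V_x$ is the sum of $\mu_v(y)$ over those $v\in\cN_n$ for which $I_v$ lies to the left of $x_0$. So $V_{xx}=0$ and $\partial_yV_x$ is continuous there. By Schwarz's theorem, $\partial_xV_y$ exists and equals $\partial_yV_x$. Together with (V i), this shows that $V$ is of class $C^2$ near $(x_0,y_0)$.
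\end{proof}

\section{Fake conformal weldings}\label{sec.fake}

\subsection{Construction of the homeomorphisms}

Let $a_j:=2^j/(1+2^j)$ and $\ell_j:=a_{j+1}-a_j$ for $j\in\Z$, so that $\sum_j\ell_j=1$. We string together copies of $G_T$ by setting
\[
g_T(a_j+\ell_j\xi):=j+G_T(\xi),\qquad j\in\Z,\quad\xi\in[0,1].
\]
The function $g_T$ is continuous on $(0,1)$, and tends to $-\infty$ at $0$ and to $+\infty$ at $1$. In the strip $W:=(0,1)\times\R$, consider the band
\[
\Omega_T:=\big\{(x,y)\in W:\ g_T(x)<y<g_T(x)+\tfrac12\big\}.
\]
The map $\lambda(z):=(e^{i\pi z}-i)/(e^{i\pi z}+i)$ sends $W$ conformally onto $\D$ and satisfies $|\lambda'|\le\pi$. It tends to $1$ as $y\to-\infty$, and to $-1$ as $y\to+\infty$. Hence $\lambda(\Omega_T)$ is a Jordan domain. With $x=(1+\operatorname{Re}\tau)/2$, its boundary is parametrized by
\[
\gamma_T(\tau):=
\begin{cases}
\lambda\big(x+ig_T(x)\big),&\operatorname{Im}\tau<0,\\
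\lambda\big(x+ig_T(x)+\tfrac i2\big),&\operatorname{Im}\tau>0,\\
-\tau,&\tau=\pm1,
\end{cases}
\qquad\tau\in\Sc .
\]
The orientation is positive, since the lower edge of the band is traversed from left to right.

Let $f_T:\D\to\Omega_T$ be the conformal map such that $\lambda\circ f_T$ agrees with $\gamma_T$ at $-1,-i,1$. By Carath\'eodory's theorem, $f_T$ extends to a homeomorphism of $\overline\D\setminus\{\pm1\}$ onto the closure of $\Omega_T$ in $W$. Its real part tends to $0$ at $-1$, and to $1$ at $1$. Writing $c(\tau):=\bar\tau$, we define
\begin{equation}\label{eq.h}
b_T:=(\lambda\circ f_T)^{-1}\circ\gamma_T,\qquad \sigma_T:=b_T\circ c\circ b_T^{-1},\qquad h_T:=c\circ\sigma_T\in\cH .
\end{equation}
The involution $\sigma_T$ fixes $\pm1$, and it exchanges points whose images lie on the same vertical line:
\begin{equation}\label{eq.sigma}
f_T(\sigma_T(\tau))=f_T(\tau)\pm\tfrac i2,\qquad\tau\in\Sc\setminus\{\pm1\}.
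\end{equation}

To see which surface is glued by $h_T$, let $X:=W/i\Z$, with projection $\Pi:W\to X$. This cylinder is conformally equivalent to the annulus $1<|z|<e^{2\pi}$. Put
\[
p:=\Pi\circ f_T\ \text{ on }\overline\D\setminus\{\pm1\},\qquad
p^*(\zeta):=\Pi\big(f_T(1/\zeta)+\tfrac i2\big)\ \text{ on }\overline{\D^*}\setminus\{\pm1\}.
\]
These maps are holomorphic in the interior. They are homeomorphisms onto the projections of the closed bands $\{g_T\le y\le g_T+\frac12\}$ and $\{g_T+\frac12\le y\le g_T+1\}$. The two projections cover $X$, and they meet exactly along the \emph{seam} $\Sigma_T$, which is the projection of the graphs of $g_T$ and $g_T+\frac12$. Since $1/h_T=\sigma_T$, the identity \eqref{eq.sigma} gives
\begin{equation}\label{eq.glue}
p=p^*\circ h_T\qquad\text{on }\Sc\setminus\{\pm1\}.
\end{equation}

\begin{theorem}[Construction of true and fake weldings]\label{thm.fake}
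The homeomorphisms $h_T$ of \eqref{eq.h} have the following properties.
\begin{enumerate}[label=(W \roman*),leftmargin=4em]
\item The map $T\mapsto h_T$ is continuous from $\Tr$ to $\cH$.
\item Every $h_T$ is almost analytic.
\item If $T$ is well-founded, then $h_T$ is not a welding.
\item If $T$ is ill-founded, then $h_T$ is a welding.
\end{enumerate}
\end{theorem}

\begin{proof}
We verify the four properties in turn.

\textbf{(W i)} We have $\sup|\gamma_T-\gamma_{T'}|\le\pi\sup|G_T-G_{T'}|$. By (G i) and Proposition~\ref{prop.classical}(ii), $b_T$ depends continuously on $T$. So does $h_T$, since composition and inversion of circle homeomorphisms are continuous.

\textbf{(W ii)} Let $Z\subset\Sc$ consist of $\pm1$ and those $\tau$ for which $g_T$ is not affine in any neighborhood of $\operatorname{Re}f_T(\tau)$. This set is compact and invariant under $\sigma_T$, so $h_T(Z)=c(Z)$. By Schwarz reflection, $f_T$ extends conformally across $\Sc\setminus Z$. It follows from \eqref{eq.sigma} that $h_T$ is real-analytic with non-vanishing derivative there.

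It remains to show that $Z$ has zero capacity. By (G iii), $Z$ is contained in the union of a countable set and the compact sets
\[
Z_j:=\{\tau:\ \operatorname{Re}f_T(\tau)\in a_j+\ell_jK_T\},\qquad j\in\Z .
\]
So it suffices to treat one $Z_j$. We use the coordinates $(\xi,y)\mapsto(a_j+\ell_j\xi,\ j+y)$, in which the lower edge of $\Omega_T$ is the graph of $G_T$. This map preserves vertical distances and does not increase areas.

Consider a curve in $\Omega_T$ which starts on the compact set $f_T(\{|z|=1/3\})$ and ends at a point of the lower edge over $K_T$. For each $n\ge1$, its endpoint lies over $P_v$ for an active node $v$ of generation $n$. By (G ii), the endpoint is an interior point of
\[
B_v:=[t^v_1,t^v_7]\times(-\infty,\,y_v+4\eta_n],
\]
and its height is below $y_v+2\eta_n$. Also by (G ii), the vertical sides of $B_v$ do not meet $\Omega_T$, and $B_v\cap\Omega_T$ lies within distance $8\eta_n$ of $\partial\Omega_T$. For all large $n$, uniformly in the curve, the starting point is therefore outside $B_v$. The curve must enter $B_v$ through the top, and after its last entry it crosses
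\[
I_v\times[y_v+2\eta_n,\ y_v+4\eta_n]
\]
from top to bottom. In the same way, using the downward spikes at $t^v_2$ and $t^v_6$, a curve which ends on the upper edge over $K_T$ crosses $I_v\times[y_v+\frac12-4\eta_n,\ y_v+\frac12-2\eta_n]$ from bottom to top, for some $v$ of generation $n$.

The density which equals $1/(2\eta_n)$ on all these rectangles, and zero elsewhere, thus gives each of our curves length at least one. By \eqref{eq.scales}, the integral of its square is at most
\[
2\cdot\frac{2\cdot3^n}{\eta_n}\cdot\frac{2\eta_nw_n}{4\eta_n^2}=2\cdot3^n\,2^{-10n}\longrightarrow0 .
\]
Hence the family of curves has modulus zero. Conformal invariance of modulus and Proposition~\ref{prop.classical}(iii) show that $Z_j$ has zero capacity.

\textbf{(W iii)} Suppose that $(f,f^*)$ is a solution for $h_T$. We may assume that $f(-1)=0$ and $f(1)=\infty$. By \eqref{eq.glue}, the maps $f\circ p^{-1}$ and $f^*\circ(p^*)^{-1}$ agree on $\Sigma_T$. Together they define a continuous bijection $\Phi:X\to\C\setminus\{0\}$ which is holomorphic off $\Sigma_T$.

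By (G iv), the closed set $\Sigma_T$ has $\sigma$-finite length. Proposition~\ref{prop.classical}(i) then shows that $\Phi$ is holomorphic on $X$. Thus $\C\setminus\{0\}$ is conformally equivalent to a bounded annulus, which contradicts Liouville's theorem.

\textbf{(W iv)} Choose an admissible $\beta$ with infinitely many ones, take $V$ from Proposition~\ref{prop.V}, and periodize it:
\[
\widehat V(x,y):=\sum_{k\in\Z}V(x,y-k).
\]
The function $\widehat V$ is convex in $x$ and vanishes for $x\le0$. For $x\ge1$ we have $\widehat V(x,y)=\widehat V(1,y)+x-1$. In particular, $0\le\widehat V_x\le1$, and $\widehat V_{yy}$ is bounded on $\R^2$. Fix $\varepsilon>0$ with $\varepsilon\sup|\widehat V_{yy}|\le1/2$. With $\xi_j:=(x-a_j)/\ell_j$, define on $W$
\[
U(x,y):=\varepsilon\sum_{j\in\Z}\ell_j\Big(\widehat V(\xi_j,y)-\xi_j\mathbf 1_{\{j<0\}}\Big).
\]
For $x$ in a compact subinterval of $(0,1)$, the terms with large positive $j$ vanish. The terms with large negative $j$ equal $\ell_j(\widehat V(1,y)-1)$, and they add up to a $C^2$ function of $y$ alone. Hence $U\in C^1(W)$, it is convex in $x$, and
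\begin{equation}\label{eq.U}
|U_{yy}|\le\tfrac12\ \text{ on }W,\qquad U_x=\varepsilon\big(j+\widehat V_x(\xi_j,y)\big)\ \text{ for }x\in[a_j,a_{j+1}].
\end{equation}
By (V iii), $U$ is of class $C^2$ with $U_{xx}=0$ outside the relatively closed set
\[
E:=\big\{(a_j+\ell_j\xi,\ y+k):\ j,k\in\Z,\ (\xi,y)\in E_\beta\big\},
\]
and $\Pi(E)\subset\Sigma_T$ by (G iii).

Lemma~\ref{lem.saddle} therefore applies to the map $F$ of \eqref{eq.F}. Since $F$ is injective and $F(z+i)=F(z)+i$, the map $F_1:=e^{2\pi F}$ descends to a continuous injection $X\to\C\setminus\{0\}$. By \eqref{eq.U}, $\operatorname{Re}F\to-\infty$ as $x\to0$ and $\operatorname{Re}F\to+\infty$ as $x\to1$, uniformly in $y$. So $F_1$ is proper. It is also open, by invariance of domain, and hence it is a homeomorphism onto $\C\setminus\{0\}$.

Lemma~\ref{lem.straight} now gives a homeomorphism $\Phi:=Q\circ F_1$ of $X$ onto $\C\setminus\{0\}$ which is conformal off $\Sigma_T$. It tends to $0$ as $x\to0$, and to $\infty$ as $x\to1$. Consequently $f:=\Phi\circ p$ and $f^*:=\Phi\circ p^*$ extend to continuous injective maps of the closed discs, with the value $0$ at $-1$ and the value $\infty$ at $1$. They are holomorphic in the open discs, whose images are disjoint, and $f=f^*\circ h_T$ by \eqref{eq.glue}. Thus $h_T$ is a welding.
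\end{proof}

\subsection{Complexity of the welding problem}

\begin{theorem}[Weldings are not Borel]\label{thm.main}
The set $\cW$ of conformal weldings is a complete analytic subset of $\cH$; in particular, it is not Borel. Moreover, there is a compact set $\mathcal K\subset\cH$ of almost analytic homeomorphisms such that $\cW\cap\mathcal K$ is complete analytic.
\end{theorem}

\begin{proof}
Let $\mathcal K:=\{h_T:T\in\Tr\}$, which is compact by (W i) and consists of almost analytic maps by (W ii). The sets $\cW$ and $\cW\cap\mathcal K$ are analytic by Lemma~\ref{lem.upper}. By (W iii) and (W iv), the preimage of either set under the continuous map $T\mapsto h_T$ is the complete analytic set $\IF$.
\end{proof}

\begin{corollary}[No Borel test and no Borel solver]\label{cor.tests}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If a Borel, or even coanalytic, subset of $\cH$ contains all weldings, then it contains an almost analytic non-welding. If it consists of weldings, then it omits an almost analytic welding.
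\item There is no Borel map $\cH\to C(\overline\D,\Ch)\times C(\overline{\D^*},\Ch)$ which assigns a solution to every welding.
\end{enumerate}
\end{corollary}

\begin{proof}
A coanalytic set cannot have the same intersection with $\mathcal K$ as $\cW$, which proves (i). As in Lemma~\ref{lem.upper}, being a solution for $h$ is a Borel relation. If a map as in (ii) existed, then $\cW$ would be the Borel set of those $h$ at which its value is a solution for $h$.
\end{proof}

\subsection{Examples}

\begin{example}[Fake weldings approaching a true one]
Let $T_n$ consist of the sequences $(0,\dots,0)$ of length at most $n$, and let $T_\infty:=\bigcup_nT_n$. The admissible words of length at most $n$ are the same for $T_n$ and $T_\infty$. So $G_{T_n}$ and $G_{T_\infty}$ have the same Schauder coefficients at all levels below $L_{n+1}$. None of the maps $h_{T_n}$ is a welding, while their limit $h_{T_\infty}$ is one.
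\end{example}

\begin{example}[True weldings approaching a fake one]
Let $T'_n$ consist of the initial segments of $(n,0,0,\dots)$. These trees are ill-founded, and they converge to the tree $T'$ which contains only the empty sequence. Hence the weldings $h_{T'_n}$ converge to the non-welding $h_{T'}$.
\end{example}

\section{Uniqueness and removable graphs}\label{sec.unique}

A single copy of the graph is enough to determine the complexity of uniqueness. Results of this type for removable sets and curves go back to Bishop \cite{Bis26}; here the curve is the graph of a H\"older function.

\begin{theorem}[Complexity of uniqueness]\label{thm.unique}
The graph of $G_T$ is removable if and only if $T$ is well-founded. Consequently, for each $\alpha<1/2$, the functions with a removable graph do not form a Borel subset of $C^\alpha([0,1])$. Moreover, the set $\cU$ is complete coanalytic.
\end{theorem}

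\begin{proof}
Extend $G_T$ by $0$ on $(-\infty,0]$ and by $1$ on $[1,\infty)$. Let $\Gamma_T$ be the Jordan curve formed by the extended graph and the point $\infty$. If $T$ is well-founded, then $\Gamma_T$ has $\sigma$-finite length by (G iv). So $\Gamma_T$ and its compact subsets are removable, by Proposition~\ref{prop.classical}(i) applied in local coordinates.

If $T$ is ill-founded, take $\beta$ and $V$ as in the proof of (W iv). Let $\kappa$ be a smooth compactly supported function which equals $1$ on $[-1,2]$, and put $U:=\varepsilon\kappa(x)V(x,y)$. This function has compact support and is convex in $x$ on $[-1,2]$. For small $\varepsilon>0$, we have $|U_{yy}|\le1/2$ everywhere and $|U_{xx}|\le1/2$ off $E_\beta$. So Lemma~\ref{lem.saddle} applies with $W=\R^2$ and $Z=E_\beta$. The map $F$ is injective and equals the identity near $\infty$, hence it is a homeomorphism of $\Ch$. Lemma~\ref{lem.straight} gives a homeomorphism $Q\circ F$ which is conformal off $E_\beta$.

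If $Q\circ F$ were a M\"obius transformation, then $F$ would be quasiconformal, and hence absolutely continuous on almost every horizontal line. However, whenever $\varphi(y)>0$, the function $V_x(\cdot,y)$ increases from $0$ to $\varphi(y)$ on $[0,1]$ and is locally constant off the null set $K_T$. Thus $\operatorname{Re}F=x+\varepsilon V_x$ is not absolutely continuous on $[0,1]$ for these $y$. It follows that $E_\beta$ is not removable, and neither are the graph and the curve $\Gamma_T$ which contain it. The assertion on $C^\alpha([0,1])$ now follows from (G i).

Finally, let $k_T\in\cH$ be the welding of $\Gamma_T$ given by the conformal maps onto its upper and lower sides which both send $-1,-i,1$ to $0,\ 1+i,\ \infty$. Since $|G_T|\le3$, the maps $z\mapsto1/(z\pm5i)$ send the two sides onto bounded Jordan domains, whose parametrized boundaries depend continuously on $T$. By Proposition~\ref{prop.classical}(ii), $T\mapsto k_T$ is continuous. We have $k_T\in\cU$ exactly when $\Gamma_T$ is removable, that is, when $T\notin\IF$. Lemma~\ref{lem.upper} completes the proof.
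\end{proof}

\begin{remark}[The H\"older exponent]
Some restriction on $\alpha$ is necessary in Theorem~\ref{thm.unique}, because every $2/3$-H\"older graph is removable \cite{Liu}. Our proof needs $\alpha<1/2$ in order to make $w_n/\eta_{n+2}^2$ small. We do not treat the range $1/2\le\alpha<2/3$.
\end{remark}

\section{Conclusion}\label{sec.conclusion}

By letting a tree select the Schauder coefficients of a H\"older function (Theorem~\ref{thm.G}), we obtained a continuous family of circle homeomorphisms in which the weldings are exactly the members with an ill-founded tree (Theorem~\ref{thm.fake}). This determines the complexity of the welding problem: existence of a solution is complete analytic, and existence of a unique solution is complete coanalytic.

There are two consequences for the search for a characterization of weldings. First, criteria which combine countably many inequalities on Borel quantities, such as distortion ratios, integrals or capacities of arcs, can be sufficient or necessary but never both. Secondly, this difficulty is not caused by singular maps. It is already present for absolutely continuous homeomorphisms which are real-analytic outside a set of zero capacity.

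Our construction gives no H\"older bound for $h_T$ or its inverse. Whether the weldings form a Borel set among the bi-H\"older homeomorphisms is a natural question for further study.

\end{document}
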